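\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}}

\title[Condensation without isotropy]{Condensation and Energy Cascade\\ in the 4-wave Kinetic Equation without Isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
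We consider the 4-wave kinetic equation of the cubic Schr\"odinger equation in three dimensions, with no symmetry or smallness assumption. For every nonzero datum with finite wave action and energy we construct a global entropy solution $(\mu_t)$, and we prove weak--strong uniqueness. We then show that all the wave action of the constructed solutions condenses at the mean wave vector $\bar k$:
\[
\frac1T\int_0^T\!\!\int|k-\bar k|\,d\mu_t\,dt\le CT^{-1/8}.
\]
For data with a polynomial lower bound the rate is $(\log T/T)^{1/4}$, and the exponent $1/4$ is optimal. The same upper bounds hold for global classical solutions. Thus every nonzero classical solution either blows up in finite time or, along a set of times of density one, converges to a Dirac mass while its energy relative to $\bar k$ escapes to infinity.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Wave turbulence theory predicts a dual cascade for the cubic Schr\"odinger equation. Whatever the initial spectrum, the wave action should collect in a single mode and the energy should leave for high frequencies \cite{DNPZ92,ZLF92}.

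This picture has been confirmed for isotropic spectra, first by Escobedo and Vel\'azquez \cite{EV15}. Recently Luo and Liu \cite{LL26} found the threshold for finite-time condensation in a family of isotropic quasilinear models. These proofs depend on two properties of radial functions: the collision integral extends to measures, and each convex function of the frequency gives a monotone quantity. Neither property is available without symmetry.

In this paper we remove the isotropy assumption for the cubic equation. The role of convexity is taken by a localized form of the entropy $\int\log n$.

\subsection{The model}
The equation is
\begin{equation}\label{eq:wke}
\partial_tn_4=\cC[n](k_4)=\int_{\R^9}\delta(\Sigma)\delta(\Omega)
\bigl[n_1n_2(n_3+n_4)-n_3n_4(n_1+n_2)\bigr]dk_1dk_2dk_3,
\end{equation}
where $n_j=n(t,k_j)$, $\Sigma=k_1+k_2-k_3-k_4$ and $\Omega=|k_1|^2+|k_2|^2-|k_3|^2-|k_4|^2$. The wave action, momentum and energy are $\cN=\int n$, $\mathcal P=\int kn$ and $\cE=\int|k|^2n$. A datum $n_0\ge0$ is \emph{admissible} if $0<\cN_0<\infty$ and $\cE_0<\infty$. Its mean wave vector is $\bar k=\mathcal P_0/\cN_0$.

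Let $L^\infty_m$ be the space with norm $\|n\|_{(m)}=\|\jp k^mn\|_\infty$. A nonnegative datum in $L^\infty_m$, $m>5$, has a unique maximal solution in $C^1([0,T^*);L^\infty_m)$; see Proposition~\ref{prop:classical}. We call it the \emph{classical solution}, and say that it \emph{blows up} if $T^*<\infty$.

Resonant quartets are rectangles:
\[
k_1=k_4+v,\qquad k_2=k_4+w,\qquad k_3=k_4+v+w,\qquad v\cdot w=0.
\]
The measure in \eqref{eq:wke} is $d\gamma=\frac12\delta(v\cdot w)\,dv\,dw$. The measure $d\Gamma=dk_j\,d\gamma$ on rectangles does not depend on $j$, and it is invariant under the eight relabelings that preserve the two diagonals. Let $S_{pq}$ be the sphere with diameter $[p,q]$, and let $\Pi_{pq}$ be the plane through $p$ orthogonal to $q-p$. The coarea formula gives
\begin{equation}\label{eq:carleman}
d\Gamma=\frac{dS(k_4)}{2|p-q|}\,dp\,dq,\qquad
\begin{cases}k_4\in S_{pq}&\text{if }(k_1,k_2)=(p,q),\\
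k_4\in\Pi_{pq}&\text{if }(k_1,k_3)=(p,q).\end{cases}
\end{equation}
Integrals over $S_{pq}$ and $\Pi_{pq}$ always refer to these two parametrizations. For $0<\kappa<1/2$ set
\[
\ell_\kappa(r)=1\wedge(r/\kappa-1)_+\wedge(2-\kappa r)_+,\qquad
\rho_\kappa=\ell_\kappa(|v|)\ell_\kappa(|w|).
\]
Thus $\rho_\kappa=1$ when both sides lie in $[2\kappa,1/\kappa]$, and $\rho_\kappa$ increases to $\rho_0:=1$ as $\kappa\downarrow0$. We write $\cC_\kappa$ for the collision operator with $d\gamma$ replaced by $\rho_\kappa d\gamma$.

The cubic terms in \eqref{eq:wke} have no meaning for general measures. After division by $n_4$, however, one term is positive and the other three are quadratic. This leads to the following weak formulation.

A \emph{test function} is $\chi=\eta^2\in C^1_c([0,\infty)\times\R^3)$, with $\eta\ge0$ Lipschitz in $k$ uniformly in $t$. Define
\begin{align*}
V_\kappa[\chi](p,q)&=\frac1{2|p-q|}\Bigl(\int_{S_{pq}}\rho_\kappa\chi_4\,dS-2\int_{\Pi_{pq}}\rho_\kappa\chi_4\,dS\Bigr),\\
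L_\kappa[\chi](p,q)&=\frac1{2|p-q|}\int_{\Pi_{pq}}(1-\rho_\kappa)(\eta_2-\eta_4)^2\,dS.
\end{align*}
Since $|k_2-k_4|=|p-q|$ on $\Pi_{pq}$, both kernels are bounded and continuous when extended by zero to $p=q$.

A \emph{state} consists of a positive function $f$, a measure $\nu\ge0$ on $\R^3$, and a symmetric measure $\sigma\ge0$ on $\R^6$ with marginals $\nu(\R^3)\nu$. Its spectrum and its pair distribution are
\[
\mu=f\,dk+\nu,\qquad \mu^{(2)}=f\otimes f+f\otimes\nu+\nu\otimes f+\sigma.
\]
For $i=1,2,3$, replace $f_i\,dk_i$ by $\mu(dk_i)$ in the measure $f_1f_2f_3f_4^{-1}dk_i\,d\gamma$. The least upper bound of these three measures is the \emph{gain measure} $\mathcal G$.

\begin{definition}[Entropy solution]\label{def:sol}
An entropy solution with admissible datum $n_0$ is a measurable family of states, indexed by a set $\cT\subset(0,\infty)$ of full measure, with the following properties.
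\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The measure $\mu_t$ has action $\cN_0$, momentum $\mathcal P_0$ and energy at most $\cE_0$.
\item The function $t\mapsto\int\jp k^{-8}|\log f_t|\,dk$ belongs to $L^2(0,T)$ for every $T$.
\item For all test functions $\chi$, all $0<\kappa<1/2$ and all $s<t$ in $\cT\cup\{0\}$,
\begin{equation}\label{eq:weak}
\begin{aligned}
\Bigl[\int\chi\log f\,dk\Bigr]_s^t\ge\int_s^t\Bigl(&\int\partial_\tau\chi\log f_\tau\,dk+\int\rho_\kappa\chi_4\,d\mathcal G_\tau\\
&+\iint\bigl(V_\kappa[\chi]-L_\kappa[\chi]\bigr)d\mu^{(2)}_\tau\Bigr)d\tau.
\end{aligned}
\end{equation}
Here $f_0=n_0$, and the case $s=0$ is void if $\int\chi(0)\log n_0=-\infty$.
\end{enumerate}
\end{definition}

\begin{remark}[Consistency]
Suppose that $\nu=0$ and that $f$ is positive, of class $C^1$ and bounded in $L^\infty_m$, $m>5$. Letting $\kappa\to0$ in \eqref{eq:weak} gives $\partial_tf\ge\cC[f]$, and conservation of action forces equality. In general $\nu$ contains the condensate, together with any defect of compactness. If $\nu$ is a Dirac mass, then $\sigma=\nu\otimes\nu$. The three contributions of $\nu$ to $\mathcal G$ are then mutually singular, so they add up, as they should for an interacting condensate.
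\end{remark}

\subsection{Main results}

\begin{theorem}[Global solutions and weak--strong uniqueness]\label{thm:exist}
Let $n_0$ be admissible.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item There is a global entropy solution with datum $n_0$ such that $\|\mu_t-n_0\|_{\mathrm{TV}}\to0$ as $t\to0$ in $\cT$.
\item If $n_0$ is a Schwartz function, then every entropy solution with datum $n_0$ has $\nu_t=0$ and agrees with the classical solution for all $t\in\cT\cap(0,T^*)$.
\end{enumerate}
\end{theorem}

The solutions in (i) are vanishing viscosity limits. We call any limit obtained as in Section~\ref{sec:limit} a \emph{constructed solution}. We measure condensation by
\[
W(t)=\int|k-\bar k|\,d\mu_t,\qquad \overline W(T)=\frac1T\int_0^TW(t)\,dt.
\]
The quantity $W(t)$ is the Wasserstein distance from $\mu_t$ to $\cN_0\delta_{\bar k}$. We write $\log^-x=\max\{-\log x,0\}$.

\begin{theorem}[Condensation]\label{thm:cond}
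Let $n_0$ be admissible, and let $\mu_t$ be a constructed solution or a global classical solution. The following bounds hold for $T\ge2$, with positive constants depending only on $n_0$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\overline W(T)\le CT^{-1/8}$. In particular, $\mu_t\to\cN_0\delta_{\bar k}$ narrowly as $t\to\infty$ along a set of density one.
\item If $\int_{B_R}\log^-n_0\le CR^3\log R$ for $R\ge2$, then $\overline W(T)\le C(\log T/T)^{1/4}$.
\item If $n_0$ is radial and $\int|k|^5n_0<\infty$, then every constructed solution has $\overline W(T)\ge cT^{-1/4}$.
\end{enumerate}
\end{theorem}

The datum $\jp k^{-9}$ satisfies the hypotheses of both (ii) and (iii). The rate in (ii) is therefore sharp up to the logarithm.

\begin{corollary}[Blow-up or dual cascade]\label{cor:cascade}
Let $0\le n_0\in L^\infty_m$, $m>5$, be nonzero. Either the classical solution blows up, or for all $T\ge2$, $R>0$, $1<p\le\infty$ and $\alpha>2$,
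\begin{gather*}
\frac1T\int_0^T\|n(t)\|_{L^p}\,dt\ge c_pT^{\frac38(1-\frac1p)},\qquad
\frac1T\int_0^T\!\!\int|k-\bar k|^\alpha n\,dk\,dt\ge c_\alpha T^{\frac{\alpha-2}8},\\
\frac1T\int_0^T\!\!\int_{|k-\bar k|\le R}|k-\bar k|^2n\,dk\,dt\le CRT^{-1/8},
\end{gather*}
while $\int|k-\bar k|^2n\,dk$ is a positive constant.
\end{corollary}

The proof rests on the entropy production inequality
\begin{equation}\label{eq:key}
\int n_1n_2n_3n_4\Bigl(\frac1{n_3}+\frac1{n_4}-\frac1{n_1}-\frac1{n_2}\Bigr)^2d\Gamma
\ge c\iint|p-q|\,n(p)n(q)\,dp\,dq,
\end{equation}
which holds with an absolute constant for every positive $n$ with finite action and energy. The total entropy is $-\infty$, so we work in a ball of radius $R$. Entropy leaves that ball at a rate at most $C\cN\cE/R$, however rough the solution is. The ball can store only a polynomial amount of entropy. Hence the right side of \eqref{eq:key} must be small at most times.

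\begin{remark}[What is not proved]
The condensation in Theorem~\ref{thm:cond} is asymptotic and averaged in time. We do not prove that an atom forms in finite time, or that the first alternative of Corollary~\ref{cor:cascade} always occurs. After blow-up we do not prove uniqueness, energy conservation, or that $\nu_t$ is singular. The kernels with $\beta>0$ of \cite{LL26} are not treated.
\end{remark}

\subsection{Related work}
Deng and Hani derived \eqref{eq:wke} from the cubic Schr\"odinger equation \cite{DH23}, and extended the derivation to the lifespan of the smooth kinetic solution \cite{DHLong}. Their data need not be radial.

For isotropic data, global measure solutions, condensation and the transfer of energy to infinity were established in \cite{EV15}. Staffilani and Tran treated more general dispersion relations \cite{ST26,STUV26}. For the kernel $\prod_j|k_j|^{2\beta}$, Luo and Liu \cite{LL26} proved that their solutions condense in finite time when $0<\beta<1/4$ and the datum has an absolutely continuous part, and that no atom forms when $1/4\le\beta\le3/4$. Equation \eqref{eq:wke} is the case $\beta=0$. For radial data these finite-time results say more than Theorem~\ref{thm:cond}(i). The exponent $1/4$ in Theorem~\ref{thm:cond} matches the scale $|k|^2\sim t^{1/2}$ of the isotropic energy transfer studied in \cite{EV15,KV15}. The corresponding isotropic theory for Bose gases is developed in \cite{Lu04,EVN15}.

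Without isotropy, local well-posedness was proved in \cite{GIT20,AL25}, and stability near equilibrium under a frequency cutoff in \cite{Men22}. Li and Lu \cite{LiLu} obtained global anisotropic solutions for the Bose gas under a smallness condition. Staffilani and Tran \cite{ST25} constructed condensing non-radial solutions of a two-dimensional 3-wave equation, whose resonances are collinear. Entropy maximizers on tori are described in \cite{EGLM}. We know of no published global existence or long-time result for \eqref{eq:wke} with general large data.

Several of our tools are adapted from other settings. The formal $H$-theorem for $\int\log n$ is classical \cite{ZLF92}. Lemma~\ref{lem:entropy} uses the algebra of the IMS localization formula and of Moser's logarithmic estimate. The proof of \eqref{eq:key} is a quantitative form of the classification of collision invariants by orthogonal additivity. Definition~\ref{def:sol} is modeled on renormalized solutions with defect measure \cite{DL89,AV02}, and Theorem~\ref{thm:exist}(ii) follows the relative entropy method, as in \cite{BDS11}. The spreading of positivity goes back to Carleman and to \cite{PW97}. Lemma~\ref{lem:kato} is a non-radial version of \cite[Lemma~5.2]{LL26}.

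\subsection{Organization of the paper}
Section~\ref{sec:regular} introduces the classical and viscous solutions. Section~\ref{sec:entropy} contains the entropy estimates, including \eqref{eq:key}. Section~\ref{sec:density} proves lower bounds for the density that are uniform in the viscosity. Theorem~\ref{thm:exist} is proved in Section~\ref{sec:solutions}, and Theorem~\ref{thm:cond} and Corollary~\ref{cor:cascade} in Section~\ref{sec:cond}.

\section{Classical and viscous solutions}\label{sec:regular}

We write
\[
u=1/n,\qquad n_{1234}=n_1n_2n_3n_4,\qquad \square\phi=\phi_3+\phi_4-\phi_1-\phi_2.
\]
The bracket in \eqref{eq:wke} equals $n_{1234}\square u$. A \emph{weight} is a symmetric function $0\le\rho\le1$ of $(|v|,|w|)$. By the symmetries of $\Gamma$,
\begin{equation}\label{eq:sym}
\int\rho\,\phi_4\,n_{1234}\square u\,d\Gamma
=\frac14\int\rho\,n_{1234}\,\square u\,\square\phi\,d\Gamma
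=\int\rho\,n_1n_2n_3\,\square\phi\,d\Gamma.
\end{equation}
Constants may depend on $n_0$ unless they are called absolute.

\subsection{The gain term}
Let $G_R[n](k_4)$ be the integral of $n_1n_2n_3\,d\gamma$ over $|v|,|w|\in[R/4,3R]$.

\begin{lemma}\label{lem:gain}
There are absolute constants $c_0,c,C>0$ such that the following bounds hold on $B_{7R/5}$, for every $n\ge0$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $n\ge\lambda$ on $B_R$ outside a set of measure $c_0R^3$, then $G_R[n]\ge cR^4\lambda^3$.
\item $G_R[n]\ge cR^4\bigl(R^{-3}\int_{B_R}u\bigr)^{-3}$.
\item $G_R[n]\ge cR^4\exp\bigl(-CR^{-3}\int_{B_R}\log^-n\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By scaling we take $R=1$. Write $k_4=|k_4|e$, choose a unit vector $e'\perp e$, and put $b=|k_4|\vee\frac12$. The square with $v,w=\frac b2(-e\pm e')$ has sides in $(1/4,3)$. Moreover $|k_1|,|k_2|\le b/\sqrt2<1$ and $|k_3|\le1/2$.

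Let $F$ be the set of $(v,w)$ with $|v|,|w|\in(1/4,3)$ and $k_1,k_2,k_3\in B_1$. It contains a neighborhood of this square, so $\gamma(F)\ge c$ uniformly for $|k_4|\le7/5$. Under the normalized restriction of $\gamma$ to $F$, each of $k_1,k_2,k_3$ has density at most $C$, by \eqref{eq:carleman}. Part (i) follows from a union bound. For (ii) and (iii), apply Jensen's inequality in the form
\[
\mathbb E[n_1n_2n_3]\ge\prod_{j=1}^3e^{\mathbb E\log n_j}\ge\prod_{j=1}^3(\mathbb Eu_j)^{-1}.\qedhere
\]
\end{proof}

\subsection{Classical solutions}
Local existence is contained in \cite{GIT20}. We include the short argument because its estimate is used again.

\begin{proposition}\label{prop:classical}
A nonzero datum $0\le n_0\in L^\infty_m$, $m>5$, has a unique maximal classical solution. It conserves $\cN$, $\mathcal P$ and $\cE$. If $n_0$ is a Schwartz function, then $n\in C^1([0,T^*);\mathcal S)$. For $0<t\le T<T^*$,
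\begin{equation}\label{eq:pointwise}
n(t)\ge c_Tn_0,\qquad n(t,k)\ge\exp\bigl(-C_T(1+|\log t|)\jp k^4\bigr).
\end{equation}
\end{proposition}
\begin{proof}
When $k_4$ and $k_1$ are fixed, both $k_2$ and $k_3$ run over planes. Hence
\begin{equation}\label{eq:rate}
\int(n_1n_2+n_1n_3+n_2n_3)\,d\gamma\le C\Bigl(\sup_{\Pi}\int_\Pi n\,dS\Bigr)\int\frac{n(p)\,dp}{|p-k_4|}\le C\|n\|_{(3)}^2,
\end{equation}
where the supremum is over all planes. Since $|k_4|^2\le|k_1|^2+|k_2|^2$, each of the four terms of $\cC$ is a bounded trilinear map on $L^\infty_m$. Also $\|\cC[n]\|_{(m')}\le C\|n\|_{(m')}\|n\|_{(3)}^2$ for all $m'\ge m$. This gives existence, uniqueness, positivity and propagation of decay. Derivatives propagate by Gronwall's inequality, because $\cC$ commutes with translations. The conservation laws follow from \eqref{eq:sym}.

The loss rate is bounded on $[0,T]$ by \eqref{eq:rate}. Therefore, for every $R$,
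\[
n(t)\ge c_Tn_0+c_T\int_0^tG_R[n(s)]\,ds.
\]
Choose $\lambda>0$ such that $\{n_0\ge\lambda\}$ has positive measure, and center all balls at a density point of this set. Put $R_j=(4/3)^jr$ with $r$ small. By Lemma~\ref{lem:gain}(i) and induction, $n(s)\ge\lambda_j$ on $B_{R_j}$ for $(1-2^{-j})t\le s\le t$, where $\lambda_1=ct$ and $\lambda_{j+1}=c2^{-j}t\lambda_j^3$. Hence $\log^-\lambda_j\le C3^j(1+|\log t|)$. Since $3<(4/3)^4$, this proves \eqref{eq:pointwise}.
\end{proof}

\subsection{The viscous cutoff equation}
For $0<\varepsilon<1/2$ we consider
\begin{equation}\label{eq:visc}
\partial_tn=\varepsilon\Delta n+\cC_\varepsilon[n],\qquad n(0)=n_0\wedge\varepsilon^{-1}+\varepsilon e^{-|k|^2}.
\end{equation}

\begin{proposition}\label{prop:visc}
For admissible $n_0$, problem \eqref{eq:visc} has a unique global solution $n^\varepsilon$ that is bounded in $L^1(\jp k^2dk)\cap L^\infty$ on bounded time intervals. It is bounded below by a positive constant on each compact subset of $[0,\infty)\times\R^3$. It conserves action and momentum, and $\cE(t)=\cE(0)+6\varepsilon\cN t$.
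\end{proposition}
\begin{proof}
The measure $\rho_\varepsilon\gamma$ is finite and compactly supported. Thus $\cC_\varepsilon$ is a bounded trilinear map on the stated space, and Duhamel's formula gives a unique local solution. Adding a large multiple of $n$ to both sides shows that $n(t)\ge e^{-At}e^{\varepsilon t\Delta}n(0)$ on each interval where $n$ is bounded. The moment identities follow from \eqref{eq:sym}.

We have $\int_\Pi n\,dS\le\|\nabla n\|_{L^1}$ for every plane, and all sides are at least $\varepsilon$ on the support of $\rho_\varepsilon$. The argument for \eqref{eq:rate} and the symmetries of $\Gamma$ therefore give
\[
\|\cC_\varepsilon[n]\|_{L^p}\le C\varepsilon^{-1}\cN\|\nabla n\|_{L^1}\|n\|_{L^p},\qquad p=1,\infty.
\]
The case $p=1$ yields
\[
\|\nabla n(t)\|_{L^1}\le C_\varepsilon t^{-1/2}+C_\varepsilon\int_0^t(t-s)^{-1/2}\|\nabla n(s)\|_{L^1}\,ds.
\]
Hence $\|\nabla n(t)\|_{L^1}\le C_{\varepsilon,T}t^{-1/2}$ for $t\le T$. The case $p=\infty$ and Gronwall's inequality then bound $\|n(t)\|_\infty$, so the solution is global.
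\end{proof}

By parabolic regularity, $\partial_tn^\varepsilon$ and $\nabla^2n^\varepsilon$ are locally in $L^p$ for $t>0$ and all $p<\infty$. This justifies the chain rules below. We regard a classical solution at positive times as the case $\varepsilon=0$. It is locally bounded below by \eqref{eq:pointwise}.

\section{Entropy estimates}\label{sec:entropy}

\subsection{Localization of the entropy}
The point of the next lemma is that localization produces only a quadratic error.

\begin{lemma}\label{lem:entropy}
Let $n$ be a viscous or classical solution, let $\chi=\eta^2$ be a test function, and let $\rho\le\rho_\varepsilon$ be a weight. Then
\begin{equation}\label{eq:entropy}
\begin{aligned}
\frac d{dt}\int\chi\log n\ge{}&\int\partial_t\chi\log n-\varepsilon\int|\nabla\eta|^2
+\int\rho\,\chi_4\Bigl(\frac{n_1n_2n_3}{n_4}+n_1n_2-2n_1n_3\Bigr)d\Gamma\\
&+\frac14\int(\rho_\varepsilon-\rho)\,n_{1234}\bigl(\square(\eta u)\bigr)^2d\Gamma
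-\int(1-\rho)\,n_1n_3(\eta_2-\eta_4)^2d\Gamma.
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Multiply the equation by $\chi u$. The viscous term contributes
\[
\varepsilon\int\bigl(\eta^2|\nabla\log n|^2-2\eta\nabla\eta\cdot\nabla\log n\bigr)\ge-\varepsilon\int|\nabla\eta|^2.
\]
Split the collision term according to $\rho_\varepsilon=\rho+(\rho_\varepsilon-\rho)$. The first part is the third integral on the right of \eqref{eq:entropy}. To the second part we apply \eqref{eq:sym} with $\phi=\chi u$, and then the identity
\[
\square u\,\square(\eta^2u)=\bigl(\square(\eta u)\bigr)^2
+\sum_{\text{diagonals }ij}(\eta_i-\eta_j)^2u_iu_j-\sum_{\text{sides }ij}(\eta_i-\eta_j)^2u_iu_j.
\]
We discard the diagonal terms. The four sides contribute equally, and $n_{1234}u_2u_4=n_1n_3$.
\end{proof}

Fix a smooth $0\le\psi\le1$ such that $\eta_R(k)=\psi(|k|^2/R^2)$ equals $1$ on $B_{4R/3}$ and vanishes outside $B_{7R/5}$.

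\begin{lemma}\label{lem:leak}
For $\eta=\eta_R$ and every $n\ge0$, with $C$ absolute,
\[
\int n_1n_3(\eta_2-\eta_4)^2d\Gamma\le C\min\{\cN^2R,\ \cN\cE/R\}.
\]
\end{lemma}
\begin{proof}
Use \eqref{eq:carleman} with $(k_1,k_3)=(p,q)$. The integrand on $\Pi_{pq}$ is supported in a set of area at most $CR^2$. The first bound follows from $(\eta_2-\eta_4)^2\le C|p-q|/R$.

For the second bound, the resonance relation gives $|k_2|^2-|k_4|^2=|q|^2-|p|^2$. Hence
\[
(\eta_2-\eta_4)^2\le|\eta_2-\eta_4|^{3/2}\le C\frac{\bigl||q|^2-|p|^2\bigr|^{3/2}}{R^3}
\le C\frac{|p-q|\,(|p|+|q|)^2}{R^3}.\qedhere
\]
\end{proof}

\subsection{A lower bound for the entropy production}
Set
\[
X[n]=\iint|p-q|\,n(p)n(q)\,dp\,dq.
\]
Let $D_{r,R}[n]$ be the integral of $n_{1234}(\square u)^2d\Gamma$ over the rectangles with vertices in $B_R$ and both sides at least $r$.

\begin{proposition}\label{prop:coercive}
There is an absolute constant $C$ such that, for every positive $n$ with finite action and energy and all $r\ge0$, $R>0$,
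\[
X[n]\le C\bigl(D_{r,R}[n]+\cN\cE/R+\cN^2r\bigr).
\]
\end{proposition}

Taking $r=0$ and $R\to\infty$ gives \eqref{eq:key}. The idea is the following. If $\square u$ is small on rectangles with a vertex at $p$, then $u$ grows more slowly than $|k-p|^4$. This is incompatible with the convergence of $\int|k-p|\,n\,dk$.

\begin{proof}
\step{Step 1. A finite family of rectangles.}
Let $J$ be an integer to be chosen. We construct rectangles with one vertex at $0$, depending on parameters
\[
\theta\in[\pi/4,\pi/4+1/20],\qquad b\in[1/8,1/4].
\]
Note that $\cos\theta,\sin\theta\in[2/3,3/4]$. Identify the plane $e_3^\perp$ with $\mathbb C$. Each $y\in\mathbb C$ is the sum of two orthogonal \emph{children},
\[
y'=ye^{i\theta}\cos\theta,\qquad y''=-iye^{i\theta}\sin\theta.
\]
Start from the root $z=b(4/3)^J$ and split $J$ times. Each of the $2^J$ leaves $y$ has $|y|=b\,a_y(\theta)$, where $(8/9)^J\le a_y(\theta)\le1$. In particular $|y|\le1/4$.

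For a leaf $y$, define $\alpha\in(0,\pi/12]$ by $\sin\alpha\cos\alpha=|y|$, and set $x_y=y+(\sin^2\alpha)e_3$. Then $|x_y|=\sin\alpha$ and $x_y\cdot(e_3-x_y)=0$. The family $\mathcal F$ consists of the following rectangles, in this order:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item for each leaf $y$, the rectangle with sides $x_y$, $e_3-x_y$ and diagonal $e_3$;
\item for each leaf $y$, the rectangle with sides $y$, $x_y-y$ and diagonal $x_y$;
\item for each other node $y$, children before parents, the rectangle with sides $y'$, $y''$ and diagonal $y$.
\end{enumerate}
The diagonal makes the angle $\alpha$ with one side in (a) and (b), and the angle $\theta$ in (c). All sides and diagonals have length in $[1/K,K]$ for some $K=K(J)$.

\step{Step 2. A pointwise inequality.}
For $p\in\R^3$, $\lambda>0$ and $O\in SO(3)$, move $\mathcal F$ by the map $\xi\mapsto\hat\xi=p+\lambda O\xi$. Put $q=\hat e_3$, and assume that $n(q)\le n(p)$.

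Call a rectangle \emph{balanced} if $(u_1+u_2)/(u_3+u_4)\in[2/3,3/2]$. An unbalanced rectangle has $|\square u|\ge\frac13\max_ju_j$, and therefore
\begin{equation}\label{eq:unbalanced}
n_{1234}(\square u)^2\ge\tfrac19\,n_in_j\qquad\text{for all }i\ne j.
\end{equation}
Go through the moved rectangles in order. As long as they are balanced, those of type (a) give $u(\hat x_y)\le\frac32(u(p)+u(q))\le3u(q)$. Those of type (b) give $u(\hat y)\le\frac32(u(p)+u(\hat x_y))\le6u(q)$ for the leaves. Those of type (c) give $u(\hat y)\le3\max\{u(\hat y'),u(\hat y'')\}$.

If all of them are balanced, we reach $u(\hat z)\le6\cdot3^Ju(q)$. Otherwise the first unbalanced rectangle has a vertex different from $p$ at which $u\le6\cdot3^Ju(q)$. We apply \eqref{eq:unbalanced} to this vertex and $p$. In both cases,
\begin{equation}\label{eq:tree}
n(p)n(q)\le6\cdot3^J\Bigl(n(p)n(\hat z)+9\sum_{\mathcal F}n_{1234}(\square u)^2\Bigr).
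\end{equation}

\step{Step 3. Integration.}
Integrate \eqref{eq:tree} against $4\pi\lambda^3d\lambda\,dO\,dp$, where $dO$ is the Haar probability measure, over the set
\[
n(q)\le n(p),\qquad p,q\in B_{R/(3K)},\qquad |p-q|\ge Kr.
\]
Then average over $(\theta,b)$. The image of this measure in the variables $(p,q)$ is $|p-q|\,dp\,dq$. Pairs with a point outside $B_{R/(3K)}$ satisfy $|p-q|\le6K(|p|^2+|q|^2)/R$. By symmetry in $(p,q)$, the left side is therefore at least
\[
\tfrac12X[n]-CK(\cN\cE/R+\cN^2r).
\]
After rescaling $\lambda$ by $|z|$, the first term on the right is at most
\[
6\cdot3^J\sup_b|z|^{-4}X[n]\le6\cdot8^4\,(243/256)^JX[n].
\]
Fix $J$ so that this is at most $X[n]/4$. It can be absorbed, since $X[n]<\infty$.

It remains to bound the sum. Every moved rectangle lies in $B_R$ and has sides at least $r$. In the coordinates $(v,w)=\lambda'(\cos\vartheta\,O'e_1,\sin\vartheta\,O'e_2)$ we have
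\[
d\gamma=4\pi^2\lambda'^{\,3}\sin\vartheta\cos\vartheta\,d\lambda'\,d\vartheta\,dO'.
\]
Consider one member of $\mathcal F$, with $k_4=p$. For fixed $(\theta,b)$, the ratio $\lambda'/\lambda$ is a constant in $[1/K,K]$, and $O'$ is $O$ times a fixed rotation. The angle $\vartheta$, which is $\theta$ or $\alpha$, stays in a compact subset of $(0,\pi/2)$. Its law under the average over $(\theta,b)$ has a bounded density, because $\partial\alpha/\partial b=a_y/\cos2\alpha\ge(8/9)^J$. Hence each member of $\mathcal F$ contributes at most $C(J)D_{r,R}[n]$.
\end{proof}

\section{Density estimates}\label{sec:density}

We now bound the local entropy of $n=n^\varepsilon$ from below, uniformly in $\varepsilon$. The loss rate has no uniform pointwise bound, so the proof of \eqref{eq:pointwise} does not apply.

\begin{lemma}\label{lem:kato}
For $0\le\phi\in C_c^\infty(\R^3)$ there is $C_\phi$, independent of $\varepsilon$, such that
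\[
\int(\phi-n(t))_+\le\int(\phi-n(0))_++C_\phi t.
\]
\end{lemma}
\begin{proof}
Let $A=\{|w|<|v|\}$. Dropping $n_1n_2n_4$ and exchanging $v$ and $w$ gives
\[
-\cC_\varepsilon[n]\le2\int_A\rho_\varepsilon n_1n_3(n_4-n_2)\,d\gamma+2\int_{A^c}\rho_\varepsilon n_1n_3n_4\,d\gamma.
\]
Put $\zeta=(\phi-n)_+$. Then
\[
\mathbf 1_{\{n_4<\phi_4\}}(n_4-n_2)\le|\phi_2-\phi_4|+\zeta_2-\zeta_4.
\]
The relabeling $1\leftrightarrow3$, $2\leftrightarrow4$ preserves $A$ and $n_1n_3$, so the contribution of $\zeta_2-\zeta_4$ integrates to zero. Together with Kato's inequality, this gives
\[
\frac d{dt}\int\zeta\le\varepsilon\|\Delta\phi\|_{L^1}+2\int n_1n_3\bigl(|\phi_2-\phi_4|+\mathbf 1_{A^c}\phi_4\bigr)d\Gamma.
\]
On $\Pi_{pq}$ the set $A^c$ is a disc of radius $|p-q|$. The integral of the bracket over $\Pi_{pq}$ is thus at most $C_\phi|p-q|$. By \eqref{eq:carleman}, the last term is at most $C_\phi\cN^2$.
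\end{proof}

\begin{proposition}\label{prop:lower}
Let $n_0$ be admissible. For $R\ge1$, $t>0$ and $0<\varepsilon\le c/R$,
\begin{equation}\label{eq:lower}
\int_{B_R}|\log n^\varepsilon(t)|\,dk\le CR^7(1+t+|\log t|).
\end{equation}
Moreover, $1/n^\varepsilon$ is bounded in $L^1$ on each compact subset of $(0,\infty)\times\R^3$ as $\varepsilon\to0$.
\end{proposition}
\begin{proof}
\step{Step 1. A differential inequality.}
Suppose that $8\varepsilon\le R\le1/(3\varepsilon)$. In Lemma~\ref{lem:entropy} take $\eta=\eta_R$, and let $\rho$ be the indicator of $|v|,|w|\in[R/4,3R]$. By \eqref{eq:carleman}, $\int\rho\chi_4n_1n_3\,d\Gamma\le C\cN^2R$. Lemma~\ref{lem:leak} then gives
\begin{equation}\label{eq:fat}
\frac d{dt}\int\eta_R^2\log n\ge\int\eta_R^2\,G_R[n]\,u-CR.
\end{equation}
This holds equally for balls with any other center.

\step{Step 2. The first ball.}
Choose $\lambda>0$ with $|\{n_0\ge\lambda\}|>0$, and center all balls at a density point of this set. It suffices to prove the proposition for these balls. Choose $r$ with $|B_{2r}\cap\{n_0<\lambda\}|\le c_0r^3/4$.

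Apply Lemma~\ref{lem:kato} to a function with $\lambda\mathbf 1_{B_r}\le\phi\le\lambda\mathbf 1_{B_{2r}}$. We find $t_*\in(0,1]$ such that $|B_r\cap\{n(t)<\lambda/2\}|\le c_0r^3$ for $t\le t_*$ and $\varepsilon\le1/\lambda$. By Lemma~\ref{lem:gain}(i), there is a constant $g_0>0$ such that $G_r[n(t)]\ge g_0$ on $B_{7r/5}$ for $t\le t_*$.

\step{Step 3. Iteration.}
Let $R_j=(4/3)^jr$, and consider only those $j$ for which $3R_j\le1/\varepsilon$. Let $S_j(t)$ and $U_j(t)$ be the averages of $\log n$ and $u$ with respect to $\eta_{R_j}^2dk$. Jensen's inequality gives $U_j\ge e^{-S_j}$ and $S_j\le C$. By Lemma~\ref{lem:gain}(ii), the function $g_{j+1}=cU_j^{-3}$ is a lower bound for $G_{R_{j+1}}[n]$ on $B_{7R_{j+1}/5}$. Thus \eqref{eq:fat} becomes
\begin{equation}\label{eq:ode}
S_j'\ge g_jU_j-C,\qquad 0<t\le t_*.
\end{equation}
Fix $\tau\in(0,t_*]$ and set
\[
\Lambda=2+|\log\tau|,\qquad t_j=\frac{j\tau}{2(j+1)},\qquad a_j=\Lambda+\frac1\tau\int_{t_j}^\tau\log^-g_j\,dt.
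\]
By \eqref{eq:ode}, $(e^{S_j})'\ge g_j-Ce^{S_j}$. Hence $e^{S_j(t)}\ge c\int_{t_j}^{t_{j+1}}g_j$ for $t\in[t_{j+1},\tau]$. Jensen's inequality in time gives
\begin{equation}\label{eq:Sj}
S_j(t)\ge-C(j+1)^2a_j,\qquad t_{j+1}\le t\le\tau.
\end{equation}
Integrating \eqref{eq:ode} now yields $\int_{t_{j+1}}^\tau g_jU_j\,dt\le C(j+1)^2a_j$. We also have
\[
\log^-g_{j+1}\le C+3\log^-g_j+3\log(1+g_jU_j).
\]
Integrate this inequality and use the concavity of the logarithm. We obtain
\[
a_{j+1}\le3a_j+3\log a_j+C\Lambda(j+1)\le3.1\,a_j+C\Lambda(j+1).
\]
Therefore $a_j\le C\Lambda(3.1)^j$. Since $3.1<(4/3)^4$, \eqref{eq:Sj} gives $S_j(\tau)\ge-C\Lambda R_j^4$. For $t>t_*$ we use $S_j'\ge-C$, which follows from \eqref{eq:fat}. As $\int\log^+n\le\cN$, this proves \eqref{eq:lower}.

\step{Step 4. The bound for $1/n$.}
On a compact interval of positive times, \eqref{eq:lower} and Lemma~\ref{lem:gain}(iii) bound $G_R[n]$ from below on $B_{7R/5}$, uniformly for small $\varepsilon$. Integrating \eqref{eq:fat} over that interval proves the last assertion.
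\end{proof}

\section{Entropy solutions}\label{sec:solutions}

\subsection{Proof of Theorem~\ref{thm:exist}(i)}\label{sec:limit}
Let $\varepsilon_j\to0$ and $n^j=n^{\varepsilon_j}$. We pass to subsequences without changing notation.

\step{Step 1. The limit of the logarithm.}
For $0\le\eta\in C_c^\infty(\R^3)$, Lemma~\ref{lem:entropy} with $\rho=0$ shows that $\int\eta^2\log n^j+C_\eta t$ is nondecreasing. Apply Helly's theorem to a countable dense family of such $\eta$, using \eqref{eq:lower}. We find that $\log n^j(t)$ converges locally weakly in the sense of measures, for every $t>0$.

By Proposition~\ref{prop:lower} and Fatou's lemma, for almost every $t$ we have
\[
\liminf_{j\to\infty}\int_{B_R}\bigl(n^j(t)+1/n^j(t)\bigr)<\infty\qquad\text{for all }R.
\]
For such $t$ the limit is a function, which we call $\log f_t$. Condition (ii) of Definition~\ref{def:sol} follows from \eqref{eq:lower}.

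\step{Step 2. The measures.}
By the energy bound, $n^jdt\to\mu_tdt$ and $(n^j\otimes n^j)dt\to\mu_t^{(2)}dt$ narrowly on bounded time intervals. Condition (i) holds for almost every $t$, and $\mu^{(2)}_t$ is symmetric with marginals $\cN_0\mu_t$. We use the inequality
\begin{equation}\label{eq:tangent}
e^z\ge e^b(1+z-b).
\end{equation}
Take $z=\log n^j(t)$ and $b$ continuous, pass to the limit, and optimize over $b$. This shows that every narrow limit point of $n^j(t)-f_t$ is a nonnegative measure. The same is then true of $(n^j(t)-f_t)^{\otimes2}$. By Fatou's lemma in time,
\[
\nu_t=\mu_t-f_t,\qquad \sigma_t=\mu_t^{(2)}-f_t\otimes\mu_t-\mu_t\otimes f_t+f_t\otimes f_t
\]
are nonnegative for almost every $t$. The marginals of $\sigma_t$ are $\nu_t(\R^3)\nu_t$, so $(f_t,\nu_t,\sigma_t)$ is a state.

Lemma~\ref{lem:kato} and conservation of action give, for almost every $t$,
\[
\|\mu_t-n_0\|_{\mathrm{TV}}\le4\|n_0-\phi\|_{L^1}+2C_\phi t.
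\]
Letting $\phi\to n_0$ along a sequence shows that the datum is attained.

\step{Step 3. The entropy inequality.}
Use Lemma~\ref{lem:entropy} with $\rho=\rho_\kappa$, discard the square, and integrate over $[s,t]$. The logarithmic terms converge by Step~1 and \eqref{eq:lower}. At $s=0$ we use $n^j(0)\ge n_0\wedge\varepsilon_j^{-1}$. The quadratic terms equal $\iint(V_\kappa[\chi]-L_\kappa[\chi])\,n^j\otimes n^j$, and their time integrals converge by Step~2.

It remains to treat the cubic term. Let $\theta_1+\theta_2+\theta_3=1$ be a continuous partition of unity in the variables (time, rectangle), and let $b_1,b_2,b_3$ be continuous functions of the same variables. Define $z_i^j$ by $n^j_1n^j_2n^j_3/n^j_4=n_i^je^{z_i^j}$. Define $z_i$ in the same way from $f$. By \eqref{eq:tangent}, the cubic term is at least
\[
\sum_{i=1}^3\int_s^t\!\!\int n^j(k_i)\,\Phi_i^j(\tau,k_i)\,dk_i\,d\tau,\qquad
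\Phi_i^j=\int\rho_\kappa\chi_4\,\theta_ie^{b_i}(1+z_i^j-b_i)\,d\gamma.
\]
The function $z_i^j$ is a signed sum of the values of $\log n^j$ at the three vertices other than $k_i$. By \eqref{eq:carleman}, it enters $\Phi^j_i$ through an integral $\int\Xi(\tau,k_i,k)\log n^j(\tau,k)\,dk$, with $\Xi$ continuous and compactly supported. Hence $\Phi_i^j$ converges uniformly in $k_i$ for almost every $\tau$. By \eqref{eq:lower} it converges in $L^1(s,t;C_0(\R^3))$. The sum above therefore tends to
\[
\sum_{i=1}^3\int_s^t\!\!\iint\rho_\kappa\chi_4\,\theta_ie^{b_i}(1+z_i-b_i)\,d\gamma\,\mu_\tau(dk_i)\,d\tau.
\]
Letting $b_i$ approximate the truncations of $z_i$ replaces $e^{b_i}(1+z_i-b_i)$ by $e^{z_i}$. The supremum over partitions of unity is then $\int_s^t\int\rho_\kappa\chi_4\,d\mathcal G_\tau\,d\tau$. This proves \eqref{eq:weak}.\qed

\subsection{Proof of Theorem~\ref{thm:exist}(ii)}
Let $N$ be the classical solution and fix $T<T^*$. Constants in this proof may depend on $N$ and $T$, but not on $\kappa$. Put $h=f/N$ and $\Psi(x)=x-1-\log x\ge0$. By conservation of action,
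\[
H(t):=\int N\log\frac Nf\,dk=\int N\Psi(h)\,dk+\nu_t(\R^3).
\]
We have $H(0)=0$ and $H\in L^2(0,T)$. We must show that $H=0$.

\step{Step 1. The relative entropy inequality.}
Since $N\ge0$, Taylor's formula gives
\[
|\nabla N(k)|^2\le CN(k)\sup_{B(k,1)}\bigl(N+|\nabla^2N|\bigr).
\]
Thus $\nabla\sqrt N$ is bounded and rapidly decreasing. Take $\chi=N\eta_R^2$ on $[0,T]$ in \eqref{eq:weak}, use $\mathcal G\ge f_1f_2f_3f_4^{-1}\Gamma$, and let $R\to\infty$. By \eqref{eq:pointwise}, we also have $[\int N\log N]_s^t=\int_s^t\int\cC[N]\log N$. Subtraction gives
\[
H(t)-H(s)\le\int_s^t(I_1+I_2+I_3+I_4)\,d\tau,
\]
where
\begin{gather*}
I_1=-\int\cC_\kappa[N]\log h-\int\rho_\kappa N_4\Bigl(\frac{f_1f_2f_3}{f_4}+f_1f_2-f_1f_3-f_2f_3\Bigr)d\Gamma,\\
I_2=-\iint V_\kappa[N]\,d(\mu^{(2)}-f\otimes f),\qquad I_3=\iint L_\kappa[N]\,d\mu^{(2)},\\
I_4=\int(\cC_\kappa[N]-\cC[N])\log h.
\end{gather*}

\step{Step 2. The main terms.}
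Use \eqref{eq:sym}, and relabel each term of $I_1$ so that it carries the factor $N_1N_2N_3$. We obtain
\begin{align*}
I_1&=-\int\rho_\kappa N_1N_2N_3\Bigl(\square\log h+\frac{h_1h_2h_3}{h_4}+h_1h_2-h_1h_3-h_2h_3\Bigr)d\Gamma\\
&=\int\rho_\kappa N_1N_2N_3\Bigl(\Psi(h_1h_3)+\Psi(h_2h_3)-\Psi(h_1h_2)-\Psi\Bigl(\frac{h_1h_2h_3}{h_4}\Bigr)\Bigr)d\Gamma\\
&\le C\iint_{|p-q|>\kappa}\frac{N(p)N(q)\Psi(h(p)h(q))}{|p-q|}\,dp\,dq.
\end{align*}
Since $|x-1|\le C(\Psi(x)^{1/2}+\Psi(x))$, we have
\[
\Psi(xy)=\Psi(x)+\Psi(y)+(x-1)(y-1)\le C\bigl(\Psi(x)+\Psi(y)+\Psi(x)\Psi(y)\bigr).
\]
The potential $N*|k|^{-1}$ is bounded, so $I_1\le C(H+H^2/\kappa)$.

Next, $-V_\kappa[N]\le C|p-q|^{-1}\mathbf 1_{\{|p-q|>\kappa\}}$. We also have $f\le2N+2N\Psi(h)$, $\nu(\R^3)\le H$ and $\sigma(\R^6)\le H^2$. Hence $I_2\le C(H+H^2/\kappa)$.

\step{Step 3. The cutoff errors.}
Let $\eta=\sqrt N$. In the integral defining $L_\kappa[N](p,q)$, the quantity $(\eta_2-\eta_4)^2$ is bounded by each of
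\[
|p-q|^2\!\int_0^1|\nabla\eta(k_4+\xi w)|^2d\xi,\qquad N_2+N_4,\qquad |p-q|\!\int_0^1|\nabla N(k_4+\xi w)|\,d\xi.
\]
The first bound gives $L_\kappa[N]\le C\kappa$ when $|p-q|\le2\kappa$, and the second gives the same when $|p-q|\ge1/\kappa$.

For the remaining pairs, $1-\rho_\kappa$ is supported where $|k_4-p|\le2\kappa$ or $|k_4-p|\ge1/\kappa$. The third bound then gives $L_\kappa[N]\le C\kappa$ if $|p|\le1/(2\kappa)$, and $L_\kappa[N]\le C$ in any case. The energy bound implies $\mu^{(2)}(\{|p|>1/(2\kappa)\})\le C\kappa^2$. Thus $I_3\le C\kappa$.

Any three vertices determine $(k_4,v,w)$ linearly. A product of three of the values $N_j$ is therefore at most $C(\jp{k_4}\jp v\jp w)^{-8}$. It follows that $|\cC_\kappa[N]-\cC[N]|\le C\kappa\jp k^{-8}$. By \eqref{eq:pointwise} and Definition~\ref{def:sol}(ii),
\[
I_3+I_4\le\kappa\,a(\tau),
\]
with $a\in L^1(0,T)$ independent of $\kappa$.

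\step{Step 4. Conclusion.}
Suppose that $H(s)=0$. Then $y=H/\kappa$ satisfies
\[
y(t)\le\int_s^t(Cy+Cy^2+a)\,d\tau.
\]
The right side is continuous in $t$. Hence $y(t)\le1$ as long as $2C(t-s)+\int_s^ta<1$. This holds on an interval whose length is independent of $s$ and $\kappa$. Letting $\kappa\to0$ gives $H=0$ there, and finitely many such intervals cover $[0,T]$.\qed

\section{Condensation}\label{sec:cond}

\subsection{Proof of Theorem~\ref{thm:cond}(i) and (ii)}
Let $n$ be a viscous or classical solution, and let $2\varepsilon R\le1$. Apply Lemma~\ref{lem:entropy} with $\rho=0$ and $\eta=\eta_R$. On the rectangles counted in $D_{2\varepsilon,R}[n]$, we have $\rho_\varepsilon=1$ and $\eta=1$ at all four vertices. Lemma~\ref{lem:leak} and Proposition~\ref{prop:coercive} give, with absolute constants,
\begin{equation}\label{eq:main}
\frac d{dt}\int\eta_R^2\log n\ge cX[n]-C\frac{\cN\cE}R-C\varepsilon(\cN^2+R).
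\end{equation}
Jensen's inequality in one of the two variables gives
\[
X[n]\ge\cN\int|k-\mathcal P/\cN|\,n\,dk.
\]
Also $\int\eta_R^2\log n\le\cN$. Integrate \eqref{eq:main} over $[\tau,T]$, and let $\varepsilon=\varepsilon_j\to0$ in the viscous case. We obtain
\begin{equation}\label{eq:final}
\int_\tau^TW(t)\,dt\le C\Bigl(1+\frac TR+\limsup_{j\to\infty}\int_{B_{2R}}\log^-n^j(\tau)\,dk\Bigr).
\end{equation}
For a classical solution the same bound holds with $n^j=n$ and $\tau>0$. In both cases $W\le C$ by the energy bound.

For (i), take $\tau=1$. The last term in \eqref{eq:final} is at most $CR^7$, by \eqref{eq:lower} or \eqref{eq:pointwise}. The choice $R=T^{1/8}$ gives $\int_0^TW\le CT^{7/8}$. A nonnegative function whose time averages tend to zero tends to zero along a set of density one. This proves (i).

For (ii), take $\tau=0$ in the viscous case, where $\log^-n^j(0)\le\log^-n_0$. In the classical case take $\tau=1$, where $n(1)\ge cn_0$. The last term in \eqref{eq:final} is then at most $CR^3\log(2R)$, and we choose $R=(T/\log T)^{1/4}$.\qed

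\subsection{Proof of Corollary~\ref{cor:cascade}}
Assume that $T^*=\infty$. At least half of the action lies in the ball of radius $2W(t)/\cN_0$ about $\bar k$. H\"older's inequality then gives $\|n(t)\|_{L^p}\ge cW(t)^{-3(1-1/p)}$. The quantity $\cE_*=\int|k-\bar k|^2n$ is positive and conserved, and H\"older's inequality also gives
\begin{equation}\label{eq:holder}
\int|k-\bar k|^\alpha n\,dk\ge\cE_*^{\alpha-1}W^{-(\alpha-2)}.
\end{equation}
Negative powers are convex. The first two bounds thus follow from Jensen's inequality in time and Theorem~\ref{thm:cond}(i). The third holds because its integral in $k$ is at most $RW(t)$.\qed

\subsection{Proof of Theorem~\ref{thm:cond}(iii)}
Now $\bar k=0$. By uniqueness $n=n^\varepsilon$ is radial. Its fifth moment $M_5$ is finite, since $n$ is bounded and $\rho_\varepsilon\gamma$ has compact support. Put $W_\varepsilon=\int|k|n$, $\omega_j=|k_j|^2$ and $g(d\omega)=2\pi\sqrt\omega\,n\,d\omega$.

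We use the standard angular integration formula \cite{EV15}: for functions of the frequencies, the measure $n_1n_2n_3\,d\Gamma$ reduces to a constant multiple of
\[
\mathbf 1_{\{\omega_4>0\}}\frac{\min_j\sqrt{\omega_j}}{\sqrt{\omega_1\omega_2\omega_3}}\,g(d\omega_1)g(d\omega_2)g(d\omega_3),\qquad\omega_4=\omega_1+\omega_2-\omega_3.
\]
Let $x\le y\le z$ be the ordered values of $\omega_1,\omega_2,\omega_3$. The kernel is at most $(yz)^{-1/2}$. Since $\square$ is a second difference,
\[
|\square\,\omega^{5/2}|\le C\sqrt z\,|\omega_1-\omega_3|\,|\omega_2-\omega_3|\le Cyz^{3/2}.
\]
In the case $\omega_3=z$, the last step uses $z\le x+y$. The product of these two bounds is $Cz\sqrt y$. By \eqref{eq:sym},
\[
M_5'\le C\cN\cE W_\varepsilon+30\varepsilon(\cN+M_5).
\]
Set $Z(t)=1+\int_0^tW_\varepsilon$. For $t\le T$ and small $\varepsilon\le1/T$, Gronwall's inequality gives $M_5\le CZ$. By \eqref{eq:holder} with $\alpha=5$, we have $Z'=W_\varepsilon\ge cZ^{-1/3}$. Therefore
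\[
\int_0^TW_\varepsilon\,dt\ge(1+cT)^{3/4}-1\ge c'T^{3/4},\qquad T\ge2.
\]
The energy bound makes $|k|$ uniformly integrable, so this inequality passes to the limit $\varepsilon\to0$.\qed

\end{document}
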